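\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\arctanh}{arctanh}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[A short proof of the stable De Giorgi conjecture in $\R^3$]
{A short proof of the stable De Giorgi conjecture in $\mathbb R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that bounded stable entire solutions of the
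Allen--Cahn equation in $\R^3$ are one-dimensional. By Modica's
inequality, the square of a Dirac operator with mass $\sqrt2\,v$
dominates the linearized operator at the solution $v$. If $v$ is stable
and not one-dimensional, this allows us to solve the Dirac equation in
$L^2$ with a source near a flat part of the zero set. The length of
that solution, multiplied by the distance to the source, gives a test
function which violates stability. Apart from Modica's inequality, the
proof uses only textbook linear theory. In particular, it needs no
curvature or separation estimates for transition layers and no result
on minimal surfaces.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Allen--Cahn equation
\begin{equation}\label{aceq}
 -\Delta v=v-v^3\qquad\text{in }\R^3,
\end{equation}
whose potential is $W(s)=\frac14(1-s^2)^2$. The linearized operator at a
solution $v$ is $L_v=-\Delta+3v^2-1$, and $v$ is called stable if
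\[
 Q_v(f):=\int_{\R^3}\bigl(|\nabla f|^2+(3v^2-1)f^2\bigr)\geq0
 \qquad\text{for all }f\in C_c^1(\R^3).
\]
By approximation, Lipschitz functions with compact support are
admissible as well.

The interest in stable solutions comes from De Giorgi's conjecture that
bounded monotone solutions are one-dimensional up to dimension eight.
Ghoussoub and Gui \cite{GG98} settled it in dimension two, and Ambrosio
and Cabr\'e \cite{AC00} in dimension three. Savin \cite{Sav09} reached
dimension eight for solutions with limits $\pm1$ in the monotone
direction, and del Pino, Kowalczyk and Wei \cite{dPKW11} found
counterexamples from dimension nine on. Monotone solutions are stable.
For stable solutions in $\R^3$, the method of \cite{AC00,AAC01} applies
once the energy is known to grow quadratically, but boundedness gives
only cubic growth.

The growth assumption was removed by Liu, Luo, Wang, Wei, Wei and Wu
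\cite{LLWWWW} and, independently, by Chan, Fern\'andez-Real, Figalli,
Florit-Simon and Serra \cite{CFFFS}. A preprint of OpenAI \cite{OAI}
treats all dimensions up to seven. Our purpose is to give a simpler
proof of the three-dimensional result.

\begin{theorem}\label{stable}
A bounded stable solution of \eqref{aceq} is either one of the constants
$\pm1$, or has the form
\begin{equation}\label{planar}
 v(x)=\tanh\Bigl(\frac{e\cdot x-b}{\sqrt2}\Bigr)
 \qquad\text{with }e\in\mathbb S^2,\ b\in\R.
\end{equation}
\end{theorem}

We call the solutions \eqref{planar} planar. It is known that
Theorem~\ref{stable}, combined with \cite{JM04,Sav09}, implies De
Giorgi's conjecture in $\R^4$; see \cite[Section~5]{LLWWWW}.

Both \cite{LLWWWW} and \cite{CFFFS} follow the strategy developed for
the free boundary problem in \cite{CFFS}. They isolate a bounded cluster
of points where $v$ is far from planar, transfer stability to the zero
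set around this cluster, and bound intrinsic areas by the Gauss--Bonnet
formula. The transfer rests on the curvature, separation and
approximation estimates of Wang and Wei \cite{WW19}, which come from a
reduction to the Toda system and are applied together with the
classification of stable minimal surfaces. The argument of \cite{OAI}
also analyses interacting layers; see the account in \cite{LZ}. None of
these steps appears below. Outside a single flat region, we never need
to know what the zero set looks like. On the other hand, our method is
specific to dimension three.

We now describe the argument. For a solution with $|v|<1$, put
\[
 h=1-v^2,\qquad m=\sqrt2\,v,\qquad \theta=\sqrt2\arctanh v,\qquad
 n=\nabla\theta,\qquad r=1-|n|^2.
\]
Modica's inequality says that $|n|\leq1$. Let $\sigma_1,\sigma_2,\sigma_3$
be the Pauli matrices. The operator $\cD=\sum_j\sigma_j\partial_j+m$,
acting on $\C^2$-valued functions, satisfies
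\[
 \cD^*\cD=L_v+h\Bigl(1-\sum_jn_j\sigma_j\Bigr)\geq L_v+\tfrac12hr,
\]
and $\cD\cD^*$ has the same lower bound. If $v$ is stable and not planar,
then $r>0$, and duality shows that $\cD\phi=f$ has a solution
$\phi\in L^2(\R^3)$ for every $f\in C_c^\infty$.

For the planar solution with $\theta=x_3$, the function
$\phi=(h/z,0)$, where $z=x_1+ix_2$, solves $\cD\phi=0$ away from the
$x_3$-axis. It just fails to be square integrable at infinity, and
$\zeta=|x||\phi|/h$ is close to $1$ along the transition layer. For a
stable nonplanar solution, we find an almost flat ball $B_R$ and a
solution $\phi$ which looks like $(h/z,0)$ there, but which \emph{is}
square integrable. A pointwise inequality, valid wherever $\cD\phi=0$
and $|x|$ is large, shows that $h\zeta$ is a good test function outside
$B_R$. Joining $\zeta$ to the constant $1$ near $\partial B_R$ costs
$CR^{-2}$, and cutting it off at infinity costs nothing because
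$\phi\in L^2$. Since $r>0$, the ball can be chosen so that the gain is
at least $c/R$. This contradicts stability.

Several ingredients have earlier sources. The functions $h,\theta,r$ and
the identity \eqref{ground} are taken from \cite{LLWWWW}, where a test
function equal to $h$ on an inner region is also joined to a different
one outside. Lemma~\ref{harnack} is known
\cite{CGS94,LZ,Gaz}, and we include its short proof. Dirac operators
with a mass that changes sign go back to Jackiw and Rebbi \cite{JR76}
and Callias \cite{Cal78}. Using the length of a spinor as a scalar test
function is an idea of Hijazi \cite{Hij86}, and the duality argument is
H\"ormander's \cite{Hor65}. Our use of the weight $|x|$ was suggested by
the Ohsawa--Takegoshi theorem \cite{OT87} and by the subharmonicity of
$\log|x|$ on minimal surfaces. For stable minimal surfaces, Ros
\cite{Ros06} used $L^2$ harmonic forms as test functions, and spinorial
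proofs of flatness were given by Stryker \cite{Str} in $\R^3$ and in
\cite{Spin4} in $\R^4$. We know of no earlier use of a Dirac operator to
classify stable Allen--Cahn solutions.

Section~\ref{prelims} contains the scalar estimates and the choice of
the flat region. In Section~\ref{dirac} we solve the Dirac equation and
prove the pointwise inequality. The solution with a pole is constructed
in Section~\ref{pole}, and Theorem~\ref{stable} is proved in
Section~\ref{finish}. Throughout, $C$ and $c$ denote positive universal
constants which may change from line to line.

\section{Preliminary estimates and a large flat region}\label{prelims}

In this section we show that a stable nonplanar solution has a large,
almost flat region whose capacity is not too small.

Let $v$ be a bounded solution of \eqref{aceq}. It is smooth, with bounded
derivatives. If $M=\sup v>1$, a limit of translates of $v$ would be a
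solution with Laplacian $M^3-M>0$ at a maximum point. The same reasoning
applies to $-v$, so $|v|\leq1$. By the strong maximum principle, either
$v\equiv\pm1$ or $|v|<1$. From now on we assume that $|v|<1$.

We use Modica's theorem \cite{Mod85}: every bounded entire solution
satisfies $|\nabla v|^2\leq2W(v)$. Since $\sqrt2\,\nabla v=hn$, this
means that $0\leq r\leq1$. The definitions and \eqref{aceq} give
\begin{equation}\label{basic}
\begin{gathered}
 \nabla m=hn,\qquad \nabla h=-mhn,\qquad \divg n=-mr,\qquad m^2+2h=2,\\
 L_v=-\Delta+m^2-h,\qquad \Delta h=m^2h-h^2|n|^2,\qquad L_vh=-h^2r.
\end{gathered}
\end{equation}
Hence, for every Lipschitz function $\zeta$ with compact support,
\begin{equation}\label{ground}
 Q_v(h\zeta)=\int\bigl(h^2|\nabla\zeta|^2-h^3r\zeta^2\bigr).
\end{equation}
We measure the size of a locally Lipschitz function $\zeta$ by
\[
 \cE(\zeta)=\int\bigl(h^2|\nabla\zeta|^2+h^3r\zeta^2\bigr)\in[0,\infty].
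\]
If $v$ is stable and $\zeta$ has compact support, then
\begin{equation}\label{gain}
 \int\Bigl(\frac34h^2|\nabla\zeta|^2-\frac12h^3r\zeta^2\Bigr)
 =\frac18\cE(\zeta)+\frac58Q_v(h\zeta)\geq\frac18\cE(\zeta).
\end{equation}

The first lemma propagates flatness from one point to its
neighbourhood. For $e\in\mathbb S^2$ we set $t_e=1-n\cdot e$. Note that
$r\leq2t_e$ and $|n-e|^2\leq2t_e$.

\begin{lemma}\label{harnack}
There is a universal constant $C_0$ such that
\begin{equation}\label{harn}
 |\nabla t_e|\leq C_0t_e,\qquad\text{and hence}\qquad
 t_e(x)\leq e^{C_0|x-x'|}t_e(x'),
\end{equation}
for all $e\in\mathbb S^2$. If $v$ is not planar, then $r>0$ everywhere,
and
\begin{equation}\label{rgrad}
 |\nabla r|\leq Cr,\qquad |\nabla n|^2\leq Cr.
\end{equation}
\end{lemma}

\begin{proof}
The function $u=ht_e=h-\sqrt2\,\partial_ev$ is nonnegative and satisfies
$L_vu=-h^2r$. Since $h^2r\leq2u$, we have $|\Delta u|\leq4u$. Harnack's
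inequality and the interior gradient estimate
\cite[Theorems~8.20 and~3.9]{GT} give $|\nabla u|\leq Cu$. As
$|\nabla h|\leq\sqrt2\,h$, this proves \eqref{harn}. If $r(x)=0$, then
$t_e(x)=0$ for $e=n(x)$. Thus $t_e\equiv0$ and $n\equiv e$, so $v$ is
planar.

Suppose that $r>0$. The first inequality in \eqref{harn} reads
$|(\nabla^2\theta)e|\leq C_0t_e$. At a given point, let $e'$ be a unit
vector orthogonal to $n$. The vectors $e=n\pm\sqrt r\,e'$ have length
one and satisfy $t_e=r$ at this point. Therefore
$|(\nabla^2\theta)n|\leq C_0r$ and $|(\nabla^2\theta)e'|\leq C_0\sqrt r$.
If $n\neq0$, the choice $e=n/|n|$ also gives
$|(\nabla^2\theta)e|\leq C_0r$. Since $\nabla r=-2(\nabla^2\theta)n$,
we obtain \eqref{rgrad}.
\end{proof}

Stability provides almost flat points on the zero set.

\begin{lemma}\label{smallr}
If $v$ is stable, it has zeros at which $r$ is arbitrarily small.
\end{lemma}

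\begin{proof}
By \eqref{basic}, $h\Delta h\geq2h^2-3h^3$. For compactly supported
$\eta$, it follows that
\[
 \int(2h^2-3h^3)\eta^2\leq\int h\Delta h\,\eta^2
 =\int h^2|\nabla\eta|^2-\int|\nabla(h\eta)|^2\leq\int h^2|\nabla\eta|^2.
\]
Suppose that $r\geq\delta>0$ on $\{h\geq1/2\}$. Then
$\frac12h^2\leq2h^2-3h^3+3\delta^{-1}h^3r$ everywhere, so stability and
\eqref{ground} give
\[
 \frac12\int h^2\eta^2\leq\Bigl(1+\frac3\delta\Bigr)\int h^2|\nabla\eta|^2.
\]
By truncation this extends to $\eta=e^{-\varepsilon|x|}$, for which it
is false when $\varepsilon$ is small.

Thus there are points $x$ with $h(x)\geq1/2$ and $r(x)$ arbitrarily
small. At such a point $|\theta(x)|<2$. With $e=n(x)/|n(x)|$,
\eqref{harn} gives $t_e\leq Cr(x)\leq1/2$ in $B_4(x)$. Hence
$\partial_e\theta\geq1/2$ in this ball, which therefore contains a zero
of $\theta$. At that zero, $r\leq2t_e\leq Cr(x)$.
\end{proof}

We write points as $x=(z,x_3)$ with $z=x_1+ix_2$, and denote by
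$D_\Lambda(z)$ the planar disc of radius $\Lambda$ about $z$, with
$D_\Lambda=D_\Lambda(0)$. We recall a standard fact about logarithmic
capacity. Let $\Lambda\geq2$, let $f$ be Lipschitz on $D_\Lambda$, and
let $\bar f(z)$ be the mean of $f$ over $D_\Lambda\cap D_1(z)$. Then
\begin{equation}\label{logcap}
 |\bar f(z)-\bar f(z')|^2\leq C\log\Lambda\int_{D_\Lambda}|\nabla f|^2
 \qquad\text{for }z,z'\in\overline{D_\Lambda}.
\end{equation}
Indeed, $f(z)$ differs from the mean of $f$ over $D_\Lambda$ by at most
$C\int_{D_\Lambda}|z-w|^{-1}|\nabla f(w)|\,dw$ \cite[Lemma~7.16]{GT}.
Averaging in $z$ replaces the kernel by $C(1+|z-w|)^{-1}$, and the
Cauchy--Schwarz inequality gives \eqref{logcap}.

The next proposition selects the region in which the source will be
placed. Inequality \eqref{cap} is the gain mentioned in the
introduction.

\begin{proposition}\label{flat}
Let $v$ be stable and not planar. There are arbitrarily large numbers
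$R$ for which, after a rigid motion depending on $R$,
\begin{equation}\label{cyl}
 |n-e_3|\leq e^{-R}\quad\text{and}\quad|\theta-x_3|\leq1
 \qquad\text{in }\Omega=\{|z|\leq2e^R,\ |x_3|\leq3R\},
\end{equation}
and every locally Lipschitz function $\zeta$ satisfies
\begin{align}
 \int_{B_{1/3}}\zeta^2&\leq CR\,\cE(\zeta),\label{cap}\\
 \int_{B_{3R}}h^2\zeta^2&\leq CR^4\cE(\zeta).\label{poinc}
\end{align}
\end{proposition}

\begin{proof}
We follow one sheet of the zero set until it has accumulated enough of
$r$, and then select a very flat piece of it.

\emph{Step 1: a large graph.}
By Lemma~\ref{smallr}, we may assume that $v(0)=0$, that $r(0)$ is as
small as we like, and that $n(0)$ is a positive multiple of $e_3$. Put
$t=t_{e_3}$, so that $t(0)\leq r(0)$. Call a radius $\Lambda$ admissible
if there is a smooth function $F$ on $\overline{D_\Lambda}$ with
$F(0)=0$ such that $\theta=0$ and $t\leq1/2$ on its graph, and
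\[
 \int_{D_\Lambda}\rho\leq1,\qquad\text{where }\rho(z)=r(z,F(z)).
\]
On such a graph $\partial_3\theta\geq1/2$, so $|\nabla F|\leq2$. By the
implicit function theorem, $F$ is unique and extends to a slightly
larger disc with $\theta=0$ on its graph. Moreover, small radii are
admissible, and so is a finite supremum of admissible radii. We claim
that, for suitable choices of the origin, there are arbitrarily large
admissible $\Lambda$ with
\begin{equation}\label{mass}
 \frac{c}{\log\Lambda}\leq\int_{D_\Lambda}\rho\leq1.
\end{equation}

If all radii are admissible, this is clear from $\rho>0$. Otherwise let
$\Lambda$ be the largest one. Then either $\int_{D_\Lambda}\rho=1$, or
$t=1/2$ above some $z\in\partial D_\Lambda$. On the graph we have
$r\leq2t\leq2r(0)e^{3C_0\Lambda}$, so in both cases $\Lambda$ is large
when $r(0)$ is small. In the first case \eqref{mass} holds. In the
second, we apply \eqref{logcap} to $f=t(\cdot,F(\cdot))$. By
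Lemma~\ref{harnack}, $\bar f(z)\geq c$, $\bar f(0)\leq Cr(0)$ and
$|\nabla f|^2\leq C\rho$, which again gives \eqref{mass}.

\emph{Step 2: the capacity bound.}
Let $f$ be Lipschitz on $D_\Lambda$. Since $|\nabla\log\rho|\leq C$, we
have $\int\rho\bar f^{\,2}\leq C\int\rho f^2$. By \eqref{mass}, there is
a point at which $\bar f^{\,2}\leq C\log\Lambda\int\rho f^2$. Together
with \eqref{logcap} and Poincar\'e's inequality, this yields
\[
 \int_{D_1(z_0)}f^2\leq C\log\Lambda\int_{D_\Lambda}
 \bigl(|\nabla f|^2+\rho f^2\bigr)
 \qquad\text{whenever }D_1(z_0)\subset D_\Lambda.
\]
We take $f(z)=\zeta(z,F(z)+s)$ and integrate over $|s|<1$. At the points
$(z,F(z)+s)$ we have $|\theta|\leq1$, hence $h\geq c$, and
$r\geq c\rho(z)$ by \eqref{rgrad}. Since $|\nabla F|\leq2$, we obtain
\begin{equation}\label{capq}
 \int_{B_{1/3}(q)}\zeta^2\leq C\log\Lambda\;\cE(\zeta),
 \qquad q=(z_0,F(z_0)).
\end{equation}

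\emph{Step 3: a flat piece.}
Define $R$ by $\Lambda=e^{(3C_0+7)R}$ and put $\ell=e^R$. The disc
$D_\Lambda$ contains at least $c\Lambda^2/\ell^2$ disjoint discs of
radius $3\ell$. On one of them, say $D_{3\ell}(z_0)$, the integral of
$\rho$ is at most $C\ell^2/\Lambda^2$. Since $|\nabla\log\rho|\leq C$,
it follows that $\rho\leq C\ell^2/\Lambda^2$ on $D_{2\ell}(z_0)$.

Let $q=(z_0,F(z_0))$ and $e=n(q)/|n(q)|$. Integrating
$|\nabla n|\leq C\sqrt r$ along the graph, we find that
$|n-e|\leq C\ell^2/\Lambda$ on the part $\Gamma$ of the graph above
$\overline{D_{2\ell}(z_0)}$. As $\nabla F=-(n_1,n_2)/n_3$, this part
lies within vertical distance $C\ell^3/\Lambda\leq1$ of the plane
through $q$ orthogonal to $e$. Let $\Omega$ be the closed cylinder with
centre $q$, axis $e$, radius $2\ell$ and half-height $3R$. Its central
disc projects into $\overline{D_{2\ell}(z_0)}$, so every point of
$\Omega$ is within distance $3R+1$ of $\Gamma$. For large $R$,
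\eqref{harn} gives
\[
 |n-e|^2\leq2t_e\leq C\ell^2\Lambda^{-1}e^{3C_0R}\leq e^{-4R}
 \qquad\text{in }\Omega.
\]
We now move $q$ to the origin and rotate $e$ to $e_3$. Since
$\theta(0)=0$, we obtain \eqref{cyl}, and \eqref{capq} becomes
\eqref{cap}.

\emph{Step 4: proof of \eqref{poinc}.}
By \eqref{cyl},
\begin{equation}\label{hdecay}
 ce^{-\sqrt2|x_3|}\leq h\leq Ce^{-\sqrt2|x_3|}\qquad\text{in }\Omega.
\end{equation}
Let $G=\{|z|<3R,\ |x_3|<1\}$, and let $\zeta_G$ be the mean of $\zeta$
over $G$. Poincar\'e's inequality gives
$\int_G|\zeta-\zeta_G|^2\leq CR^2\cE(\zeta)$. With \eqref{cap}, this
implies $\zeta_G^2\leq CR^2\cE(\zeta)$, and so
$\int_G\zeta^2\leq CR^4\cE(\zeta)$. For $|z|<3R$, $|s|<1$ and
$|x_3|<3R$, the fundamental theorem of calculus and \eqref{hdecay} give
\[
 (h^2\zeta^2)(z,x_3)\leq2h(z,x_3)^2\zeta(z,s)^2
 +CR\int_{-3R}^{3R}\bigl(h^2|\partial_3\zeta|^2\bigr)(z,s')\,ds'.
\]
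Integration in $s$, $x_3$ and $z$ proves \eqref{poinc}.
\end{proof}

\section{Test functions from a Dirac operator}\label{dirac}

In this section we prove two facts about the operator $\cD$: it is
solvable in $L^2$, and its solutions produce test functions for
\eqref{gain}.

We equip $\C^2$ with the real inner product
$\langle\phi,\psi\rangle=\operatorname{Re}(\bar\phi_1\psi_1+\bar\phi_2\psi_2)$
and write $\wh a=\sum_ja_j\sigma_j$ for a vector $a$, where
\[
 \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
 \sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
 \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
For $a,b,d\in\R^3$, the matrix $\wh a$ is Hermitian, and
\begin{equation}\label{pauli}
 \wh a\,\wh b=a\cdot b+i\,\wh{a\times b},\qquad
 \wh a\,\wh b\,\wh d-\wh d\,\wh b\,\wh a=2i\det(a,b,d).
\end{equation}
In particular,
$\langle\wh a\phi,\wh b\phi\rangle=(a\cdot b)|\phi|^2$. The operator
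$D=\sum_j\sigma_j\partial_j$ satisfies $D^2=\Delta$. By Plancherel's
theorem, $\|D\psi\|_2=\|\nabla\psi\|_2$ whenever $\psi$ and $D\psi$
belong to $L^2(\R^3)$. We set $\cD=D+m$, with formal adjoint
$\cD^*=-D+m$. Since $\nabla m=hn$,
\begin{equation}\label{square}
 \cD^*\cD=-\Delta+m^2-h\wh n=L_v+h(1-\wh n),\qquad
 \cD\cD^*=L_v+h(1+\wh n).
\end{equation}

The following proposition is false for planar solutions. It depends on
the strict inequality $r>0$.

\begin{proposition}\label{solve}
Let $v$ be stable and not planar. For every $g\in C_c^\infty(\R^3;\C^2)$
there is a smooth $\xi\in H^1(\R^3;\C^2)$ such that
\[
 \cD\xi=g,\qquad \cE(|\xi|/h)\leq8\|g\|_2^2.
\]
\end{proposition}

\begin{proof}
Let $\psi\in C_c^\infty(\R^3;\C^2)$. The eigenvalues of $1\pm\wh n$ are
at least $1-|n|\geq r/2$, and $|\nabla\psi|\geq|\nabla|\psi||$.
Therefore \eqref{square}, \eqref{ground} and \eqref{gain} give
\begin{equation}\label{coercive}
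 \min\bigl\{\|\cD\psi\|_2^2,\|\cD^*\psi\|_2^2\bigr\}
 \geq Q_v(|\psi|)+\frac12\int hr|\psi|^2\geq\frac18\cE(|\psi|/h).
\end{equation}
The right-hand side is at least $\frac18\int hr|\psi|^2$, and $hr$ has a
positive minimum on the support of $g$. Hence
$\cD^*\psi\mapsto\int\langle g,\psi\rangle$ is a well-defined bounded
linear functional on a subspace of $L^2$. The Riesz representation
theorem provides $\xi\in L^2$ with $\cD\xi=g$ in the sense of
distributions. Then $D\xi=g-m\xi\in L^2$, so $\xi\in H^1$, and $\xi$ is
smooth by elliptic regularity. Finally,
\[
 \cE(|\psi|/h)=\int\Bigl(\bigl|\nabla|\psi|+mn|\psi|\bigr|^2+hr|\psi|^2\Bigr)
\]
is continuous in $\psi\in H^1$. Thus \eqref{coercive} holds for
$\psi=\xi$ by density.
\end{proof}

For a smooth $\C^2$-valued function $\phi$, we define
\begin{equation}\label{defJ}
 \zeta=\frac{|x||\phi|}{h},\qquad
 J[\phi]=\frac12h^2\nabla(\zeta^2)-\langle\phi,\wh x\phi\rangle\,n.
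\end{equation}
The function $\zeta$ is locally Lipschitz, and the vector field $J[\phi]$
is smooth. The next proposition is the main computation of the paper.
It shows that the integrand in \eqref{gain} is bounded by a divergence.
No assumption on the level sets of $v$ is made.

\begin{proposition}\label{key}
If $\cD\phi=0$ in an open subset of $\{|x|>24\}$, then almost everywhere
in that set
\[
 \frac34h^2|\nabla\zeta|^2-\frac12h^3r\zeta^2\leq\divg J[\phi].
\]
\end{proposition}

\begin{proof}
We compute $\divg J$ exactly, complete a square, and absorb the
remaining terms by using the Dirac equation once more. Put
\begin{gather*}
 y=\frac{x}{|x|^2},\qquad \gamma=y\cdot n,\qquad a=n\times y,\\
 U=|x|\phi,\qquad V=\wh yU,\qquad E=(1-\wh n)U,\qquad
 P_j=h\,\partial_j(U/h)=\partial_jU+mn_jU.
\end{gather*}
Then $|U|=h\zeta$ and $J_j=\langle U,P_j\rangle-\langle U,V\rangle n_j$.
The equations $\cD\phi=0$ and $\cD^*\cD\phi=0$ become
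\begin{equation}\label{Ueq}
 \sum_j\sigma_jP_j=V-mE,\qquad
 \Delta U=(m^2-h\wh n)U+2\,y\cdot\nabla U.
\end{equation}
Expanding $|E|^2$ gives
\begin{equation}\label{Eid}
 2\langle U,\wh nE\rangle=2\langle U,(\wh n-|n|^2)U\rangle=r|U|^2-|E|^2.
\end{equation}

\emph{Step 1: the divergence.}
By \eqref{basic}, $\divg(mn)-m^2|n|^2=h|n|^2-m^2$. Hence \eqref{Ueq} and
\eqref{Eid} yield
\begin{align*}
 \sum_j\partial_j\langle U,P_j\rangle
 &=|P|^2+\bigl\langle U,\Delta U+(h|n|^2-m^2)U\bigr\rangle\\
 &=|P|^2+\frac h2\bigl(|E|^2-r|U|^2\bigr)
   +2\sum_j\langle y_jU,P_j\rangle-2m\gamma|U|^2.
\end{align*}
Next, $(n\cdot\nabla)\wh y=|y|^2\wh n-2\gamma\wh y=-\wh y\,\wh n\,\wh y$
and $\divg n=-mr$, so
\[
 \divg\bigl(\langle U,V\rangle n\bigr)
 =2\sum_j\langle n_jV,P_j\rangle-\langle V,\wh nV\rangle
  -m(1+|n|^2)\langle U,V\rangle.
\]
We subtract the second formula from the first. By \eqref{Ueq}, the terms
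with a factor $m$ combine to
\[
 m\bigl\langle V,(1+|n|^2-2\wh n)U\bigr\rangle
 =\bigl\langle(1-\wh n)V,mE\bigr\rangle
 =\Bigl\langle(1-\wh n)V,\,V-\sum_j\sigma_jP_j\Bigr\rangle.
\]
Since $|V|=|y||U|$, it follows that
\begin{equation}\label{divone}
 \divg J=|P|^2+\sum_j\langle M_jU,P_j\rangle+|y|^2|U|^2
 +\frac h2\bigl(|E|^2-r|U|^2\bigr),
\end{equation}
where, by \eqref{pauli},
\[
 M_j=2y_j-2n_j\wh y-\sigma_j(1-\wh n)\wh y
 =\wh y\sigma_j-\wh n\sigma_j\wh y
 =\wh y\sigma_j(1-\wh n)+2ia_j.
\]

\emph{Step 2: completing the square.}
Set $\Pi_j=P_j+ia_jU$. As $|y|^2-|a|^2=\gamma^2+r|y|^2$, we have
\[
 |P|^2+2\sum_j\langle ia_jU,P_j\rangle+|y|^2|U|^2
 =|\Pi|^2+\bigl(\gamma^2+r|y|^2\bigr)|U|^2.
\]
Moreover, $\wh y\,\wh a=i(|y|^2\wh n-\gamma\wh y)$, so \eqref{Eid} gives
\[
 \sum_j\langle\wh y\sigma_jE,P_j-\Pi_j\rangle
 =-\langle\wh y\,\wh aE,iU\rangle
 =\frac12|y|^2\bigl(|E|^2-r|U|^2\bigr)+\gamma\langle E,V\rangle.
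\]
With the notation $T=\bigl(|\Pi|^2+\gamma^2|U|^2+\frac h2|E|^2\bigr)^{1/2}$,
identity \eqref{divone} becomes
\begin{equation}\label{divtwo}
 \divg J+\frac12hr|U|^2
 =T^2+\frac12|y|^2\bigl(|E|^2+r|U|^2\bigr)
 +\sum_j\langle\wh y\sigma_jE,\Pi_j\rangle+\gamma\langle E,V\rangle.
\end{equation}

\emph{Step 3: absorption.}
Note that $\sqrt3\,|\Pi|+|\gamma||U|\leq2T$. Thus the last two terms in
\eqref{divtwo} have total absolute value at most $2|y||E|T$. To bound
$|E|$, we insert $i\wh a=\gamma-\wh y\,\wh n$ into the first equation of
\eqref{Ueq} and obtain
\[
 mE=\gamma U+\wh yE-\sum_j\sigma_j\Pi_j,
 \qquad\text{so}\qquad |m||E|\leq2T+|y||E|.
\]
Since $\frac12m^2+h=1$,
\[
 |E|\leq\frac{|m||E|}{\sqrt2}+\sqrt h\,|E|
 \leq2\sqrt2\,T+\frac{|y||E|}{\sqrt2}.
\]
For $|y|<1/24$ this implies $|E|\leq3T$, and so $2|y||E|T\leq T^2/4$.
Consequently
\[
 \divg J+\frac12h^3r\zeta^2\geq\frac34T^2\geq\frac34|\Pi|^2.
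\]
Finally, $\langle U,\Pi_j\rangle=\langle U,P_j\rangle=h^2\zeta\,\partial_j\zeta$.
Hence $|\Pi|\geq h|\nabla\zeta|$ where $\zeta>0$, while $\nabla\zeta=0$
almost everywhere on $\{\zeta=0\}$.
\end{proof}

\section{A square integrable solution with a pole}\label{pole}

In this section $v$ is stable and not planar, and we fix a large $R$ and
coordinates as in Proposition~\ref{flat}. We cut off the model solution
$(h/z,0)$ and correct it by Proposition~\ref{solve}. The correction is
exponentially small on the annulus $A=\{R<|x|<2R\}$, so the cost of
joining $\zeta$ to $1$ can be computed from the model.

\begin{proposition}\label{polesol}
There is a smooth $\phi\in L^2(\R^3;\C^2)$ with $\cD\phi=0$ in
$\{|x|>R\}$ such that the quantities \eqref{defJ} satisfy
\begin{equation}\label{cost}
 \int_A\Bigl(h^2|\nabla\zeta|^2+\frac{h^2(\zeta-1)^2}{R^2}
 +\frac{|J[\phi]|}{R}\Bigr)\leq\frac{C}{R^2}.
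\end{equation}
\end{proposition}

\begin{proof}
Fix a smooth function $k:\C\to\C$ with $k(z)=1/z$ for $|z|\geq1$, and a
smooth function $\chi_0:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$
and $0$ on $[2,\infty)$. Put
\[
 \chi=\chi_0(e^{-R}|z|)\,\chi_0(4|x_3|/R),\qquad
 \omega=\begin{pmatrix}1\\0\end{pmatrix},\qquad \phi_0=\chi kh\,\omega.
\]
Since $\nabla h=-mhn$, we have $\cD\phi_0=f+g$, where
\[
 f=\chi h\begin{pmatrix}0\\ \partial_1k+i\partial_2k\end{pmatrix},\qquad
 g=kh\bigl(\wh{\nabla\chi}+m\chi(1-\wh n)\bigr)\omega.
\]
Because $1/z$ is holomorphic, $f$ is supported in
$\{|z|\leq1,\ |x_3|\leq R/2\}\subset B_R$.

We claim that $\|g\|_2\leq Ce^{-cR}$. The support of $\chi$ lies in
$\Omega$, where \eqref{hdecay} holds, and $\int_{|z|\leq2e^R}|k|^2\leq CR$.
In this region $|(1-\wh n)\omega|=|n-e_3|\leq e^{-R}$, and the
horizontal gradient of $\chi$ is at most $Ce^{-R}$. The bounded
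derivative $\partial_3\chi$ is supported in $\{|x_3|\geq R/4\}$, where
$h\leq Ce^{-cR}$. These facts prove the claim.

Let $\xi$ be the solution of $\cD\xi=-g$ from Proposition~\ref{solve},
and set $\phi=\phi_0+\xi$. Then $\phi\in L^2$ and $\cD\phi=f$. By
\eqref{poinc},
\[
 \int_{B_{3R}}|\xi|^2\leq CR^4\cE(|\xi|/h)\leq CR^4\|g\|_2^2\leq Ce^{-cR}.
\]
Let $\beta\in C_c^\infty(B_{3R})$ be a standard cutoff equal to $1$ on
$B_{2R}$. From $\|\nabla(\beta\xi)\|_2=\|D(\beta\xi)\|_2$ and
$D\xi=-g-m\xi$, we deduce that
\begin{equation}\label{xismall}
 \|\xi\|_{H^1(A)}\leq Ce^{-cR}.
\end{equation}

We now prove \eqref{cost}. On $A$ we have
$|\phi_0|+|\nabla\phi_0|\leq Ch$ and
$h\zeta+h|\nabla\zeta|\leq CR(|\phi|+|\nabla\phi|)$. Also, $J[\phi]$ is a
quadratic expression in $(\phi,\nabla\phi)$ with coefficients bounded by
$CR^2$. By \eqref{hdecay} and \eqref{xismall}, the part of $A$ where
$|x_3|\geq R/4$ therefore contributes at most $Ce^{-cR}$ to
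\eqref{cost}. For the same reasons,
\[
 \int_A\bigl|J[\phi]-J[\phi_0]\bigr|\leq Ce^{-cR}.
\]

On the remaining part $A'=A\cap\{|x_3|<R/4\}$, we have $|z|\geq R/2$ and
$\phi_0=h\omega/z$. Thus $\zeta=\zeta_0\,|\omega+z\xi/h|$ with
$\zeta_0=|x|/|z|$, and
\[
 h|\zeta-1|\leq h|\zeta_0-1|+2R|\xi|,\qquad
 h|\nabla\zeta|\leq h|\nabla\zeta_0|+CR\bigl(|\xi|+|\nabla\xi|\bigr).
\]
In view of \eqref{xismall}, it only remains to estimate the model terms.
Since $\zeta_0^2=1+x_3^2/|z|^2$ and $\langle\omega,\wh x\omega\rangle=x_3$,
\[
 J[\phi_0]=h^2\Bigl(\frac{x_3}{|z|^2}(e_3-n)
 -\frac{x_3^2}{|z|^4}(x_1,x_2,0)\Bigr)\qquad\text{on }A'.
\]
Consequently, on $A'$,
\[
 |\zeta_0-1|\leq\frac{Cx_3^2}{R^2},\qquad
 |\nabla\zeta_0|\leq\frac{C|x_3|}{R^2},\qquad
 |J[\phi_0]|\leq Ch^2\Bigl(e^{-R}+\frac{x_3^2}{R^3}\Bigr).
\]
By \eqref{hdecay}, $\int_Ah^2(1+x_3^4)\leq CR^2$, and \eqref{cost}
follows.
\end{proof}

\section{Proof of the classification theorem}\label{finish}

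We now compare the cost \eqref{cost} with the gain \eqref{cap}.

\begin{proof}[Proof of Theorem~\ref{stable}]
Suppose that $v$ is bounded and stable, but neither $\pm1$ nor planar.
Take a large $R>24$ as in Proposition~\ref{flat}, and let $\phi$,
$\zeta$ and $J=J[\phi]$ be given by Proposition~\ref{polesol}. For
$S>2R$, choose smooth cutoffs $\eta,\tau:\R^3\to[0,1]$ such that
\begin{gather*}
 \eta=0\text{ near }\overline{B_R},\qquad
 \eta=1\text{ outside }B_{2R},\qquad |\nabla\eta|\leq2/R,\\
 \tau=1\text{ in }B_S,\qquad
 \tau=0\text{ outside }B_{2S},\qquad |\nabla\tau|\leq2/S.
\end{gather*}
Our test function is
\[
 w=\tau(1-\eta+\eta\zeta).
\]
It is Lipschitz with compact support, equals $1$ in $B_R$, and satisfies
$w\geq\eta\tau\zeta\geq0$. We put $A_S=B_{2S}\setminus B_S$ and
$\delta_S=\|\phi\|_{L^2(A_S)}$. Since $\phi\in L^2$, we have
$\delta_S\to0$ as $S\to\infty$.

We first estimate the errors in the two annuli. On $A$ we have
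$\nabla w=\eta\nabla\zeta+(\zeta-1)\nabla\eta$, so \eqref{cost} gives
\begin{equation}\label{inner}
 \int_A\Bigl(h^2|\nabla w|^2+|J|\,|\nabla(\eta^2\tau^2)|\Bigr)\leq\frac C{R^2}.
\end{equation}
On $A_S$ we have
\[
 \tau\nabla\zeta=\nabla w-\zeta\nabla\tau,\qquad
 h\zeta|\nabla\tau|\leq4|\phi|,\qquad
 |J|\leq h^2\zeta|\nabla\zeta|+|x||\phi|^2.
\]
It follows that $h^2|\nabla w|^2\leq\tau^2h^2|\nabla\zeta|^2+8|\phi|\,h|\nabla w|$
and $\tau|\nabla\tau||J|\leq4|\phi|\,h|\nabla w|+20|\phi|^2$ there. Hence
\begin{equation}\label{outer}
 \int_{A_S}\Bigl(\frac34h^2\bigl(|\nabla w|^2-\tau^2|\nabla\zeta|^2\bigr)
 +|J|\,|\nabla(\eta^2\tau^2)|\Bigr)
 \leq C\delta_S\,\cE(w)^{1/2}+C\delta_S^2.
\end{equation}

Next, we multiply the inequality of Proposition~\ref{key} by
$\eta^2\tau^2$ and integrate by parts. Since $w\geq\eta\tau\zeta$, we
obtain
\[
 \int\Bigl(\frac34\eta^2\tau^2h^2|\nabla\zeta|^2-\frac12h^3rw^2\Bigr)
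 \leq\int|J|\,|\nabla(\eta^2\tau^2)|.
\]
Outside $A\cup A_S$ we have $\nabla w=\eta\tau\nabla\zeta$ and
$\nabla(\eta^2\tau^2)=0$ almost everywhere. Therefore \eqref{gain},
\eqref{inner} and \eqref{outer} yield
\[
 \frac18\cE(w)\leq\int\Bigl(\frac34h^2|\nabla w|^2-\frac12h^3rw^2\Bigr)
 \leq\frac C{R^2}+C\delta_S\,\cE(w)^{1/2}+C\delta_S^2.
\]
Thus $\cE(w)\leq C(R^{-2}+\delta_S^2)$. As $w=1$ in $B_{1/3}$,
inequality \eqref{cap} now gives
\[
 1\leq CR\,\cE(w)\leq\frac CR+CR\,\delta_S^2.
\]
Letting $S\to\infty$ with $R$ fixed, we conclude that $R\leq C$. This is
impossible, because $C$ is universal and $R$ can be taken arbitrarily
large.
\end{proof}

\end{document}
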